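\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label=(\roman*)}
\setlist[enumerate]{leftmargin=*}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\Bord}{\mathcal{B}\mathrm{ord}}
\newcommand{\PShN}{\mathrm{PSh}^{\mathbb N}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\N}{\mathbb N}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\holim}{holim}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
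\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title{A Madsen--Weiss theorem for open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the homology of the classifying space of the full diffeomorphism group of an open manifold of dimension $2n\geq 6$ with finitely many ends, provided that each end has infinite genus and that its tangential $n$-type stabilises. The answer is given by a Madsen--Tillmann spectrum taken relative to the ends, and no assumption is made on fundamental groups. We also show that the moduli space of such bordism-ends, in the sense of Mezher, has the homology of the classifying space of the bordism category. Both results follow from an acyclicity theorem for moduli spaces of open manifolds. For the infinite connected sum of copies of $S^n\times S^n$, the homology is that of the $n$-th Postnikov stage of $\BO$, in contrast with the uncountable homology found for surfaces.
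\end{abstract}

\maketitle

\section{Introduction}
Let $W$ be a smooth open manifold. The boundaries of a compact exhaustion of $W$ form a sequential diagram in the bordism $\infty$-category $\Bord$. Mezher \cite{Mezher} shows that this diagram determines a canonical object of the free sequential colimit completion $\PShN(\Bord)$, the \emph{bordism-end} of $W$. He also shows that the fibres of the resulting map
\[
\textstyle\bigsqcup_{[W]}\BDiff(W)\longrightarrow \cE:=\PShN(\Bord)^\simeq
\]
are unions of classifying spaces of compactly supported diffeomorphism groups. When $W$ has even dimension and infinite genus, the homology of the fibres is within reach of the theorems of Madsen--Weiss \cite{MW} and Galatius--Randal-Williams \cite{GRW14,GRW17}. Those theorems do not apply to the total space or to the base, which see diffeomorphisms that are non-trivial arbitrarily far out. We have four objectives, all in dimensions $2n\geq6$:
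\begin{enumerate}[label=Objective (\roman*)]
\item Compute the homology of $\BDiff(W)$ for open manifolds $W$ of infinite genus.
\item As an intermediate step, single out a class of open manifolds whose moduli spaces are acyclic.
\item Compute the homology of the corresponding components of $\cE$.
\item Make the answers explicit for infinite connected sums.
\end{enumerate}

We start with the first objective. A map is \emph{acyclic} if its homotopy fibres have the integral homology of a point, or equivalently if it is an isomorphism on homology with all local coefficients. The \emph{$n$-type} of a manifold $X$ is the map $\theta$ in the Moore--Postnikov factorisation $X\to B\xrightarrow{\theta}\BO$ of its stable tangent bundle into an $n$-connected and an $n$-coconnected map. We write $\MT\theta$ for the Thom spectrum of $-\gamma_{2n}$ over $B\times_{\BO}\BO(2n)$, and $W_{1,1}=S^n\times S^n\setminus\mathrm{int}(D^{2n})$.

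Call an isolated end of a $2n$-manifold \emph{$n$-stable} if it has a cofinal sequence of closed connected neighbourhoods $U_0\supset U_1\supset\cdots$, submanifolds with compact boundary, whose $n$-types agree. This means that the inclusions are isomorphisms on $\pi_k$ for $k<n$, and that the groups $\pi_n(U_i)$ have the same image in $\pi_n(\BO)$. The end has \emph{infinite genus} if every $U_i$ contains a copy of $W_{1,1}$.

Suppose that $W$ has finitely many ends, all $n$-stable. Let $\theta\colon B\to\BO$ be the $n$-type of $W$, and let $\theta_\infty\colon B_\infty\to\BO$ be the disjoint union of the $n$-types of its ends. Inclusion induces a map $u\colon B_\infty\to B$ over $\BO$. Put
\[
\MT(u):=\mathrm{cofib}(\MT\theta_\infty\to\MT\theta),
\]
and let $\hAut(u)$ be the group of homotopy automorphisms of the arrow $u$ over $\BO$. The following is proved in \S\ref{sec:proofA}.

\begin{bigthm}\label{thmA}
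Let $W$ be a connected open manifold of dimension $2n\geq6$, with empty boundary and finitely many ends, each of which is $n$-stable and has infinite genus. Then there is a map
\[
\BDiff(W)\longrightarrow \Omega^\infty\MT(u)\hq\hAut(u)
\]
which is acyclic onto the path component that it hits.
\end{bigthm}

Here $\Diff(W)$ is the group of all diffeomorphisms, with the weak $C^\infty$-topology. For example, let $M$ be any compact connected manifold with non-empty boundary, and form the connected sum of its interior with a sequence of copies of $S^n\times S^n$ going out each end. The theorem applies to this manifold, and $u$ is the map of $n$-types induced by $\partial M\subset M$.

The theorem has the shape of \cite[Corollary 1.9]{GRW17}, which treats closed simply connected manifolds in a range of degrees. Here there is no range, and no condition on fundamental groups. We do not treat dimension four, infinitely many ends, or ends that are not $n$-stable.

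\subsection{Objective (ii): saturated manifolds}
Fix an $n$-coconnected map $\theta\colon B\to\BO$, with $B$ connected and with countable homotopy groups. We call a $2n$-dimensional $\theta$-manifold \emph{saturated} if its map to $B$ is $n$-connected, both globally and at infinity, and if it contains a locally finite infinite family of disjoint copies of $W_{1,1}$ (Definition \ref{dfn:saturated}). Write $\cN^\theta(Y)$ for the moduli space of saturated $\theta$-manifolds with boundary $Y$. Most of the paper is spent on the following result (Theorems \ref{thm:connected} and \ref{thm:acyclic}).

\begin{bigthm}\label{thmB}
Let $2n\geq6$. For every $(2n-1)$-dimensional $\theta$-manifold $Y$ without boundary, compact or not, the space $\cN^\theta(Y)$ has the integral homology of a point.
\end{bigthm}

In degree zero this says that $Y$ bounds exactly one saturated manifold, which is a non-compact form of Kreck's stable diffeomorphism theorem \cite{Kreck}. In higher degrees we prove that a certain gluing map is surjective on homology, and then that it is zero by an infinite repetition trick. This pattern goes back to Mather \cite{Mather}, Wagoner \cite{Wagoner} and de la Harpe--McDuff \cite{HM}. Palmer--Wu \cite{PW1} used a version of it for Cantor tree surfaces.

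The difficulty lies in surjectivity. As in \cite{GRW17}, we split off handles from a bundle of manifolds, using dual spheres in the middle dimension. But the resolutions used there rely on disjointness being an open condition, which is false for proper embeddings of infinitely many handles. Instead we cut the fibres into compact chambers. In each chamber the problem becomes a lifting problem, which is solved by the multiple disjunction theorem of Goodwillie--Klein \cite{GK}, and infinitely many independent lifting problems can be solved at once.

\subsection{Objective (iii): bordism-ends}
Let $\cE^\theta=\PShN(\Bord^\theta)^\simeq$, and let $\cZ^\theta\subset\cE^\theta$ be the union of the components given by ends of saturated manifolds with compact boundary. There is a canonical map from $\cE^\theta$ to the classifying space $|\Bord^\theta|$, and the latter is $\Omega^{\infty-1}\MT\theta$ by \cite{GMTW}. We prove the following in \S\ref{sec:proofC}.

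\begin{bigthm}\label{thmC}
For $2n\geq 6$ and $\theta$ as above, the map
\[
\cZ^\theta\longrightarrow|\Bord^\theta|\simeq\Omega^{\infty-1}\MT\theta
\]
is acyclic. If $Z\in\cE$ is the bordism-end of an $n$-stable end of infinite genus with $n$-type $\theta$, then there is a map $\mathrm{BAut}(Z)\to\Omega^{\infty-1}\MT\theta\hq\hAut(\theta)$ which is acyclic onto a path component.
\end{bigthm}

On path components, this classifies saturated ends by the $\theta$-bordism class of a cross-section. In general it realises the classifying space of the bordism category as the plus construction of a moduli space of ends.

\subsection{Objective (iv): infinite connected sums}
Let $W_\infty$ be the one-ended connected sum of infinitely many copies of $S^n\times S^n$.

\begin{bigcor}\label{corD}
Let $2n\geq6$.
\begin{enumerate}
\item There is an acyclic map $\BDiff(W_\infty)\to\tau_{\leq n}\BO$. In particular, the orientation-preserving mapping class group of $W_\infty$ is perfect.
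\item Let $P$ be a closed connected $(2n-1)$-manifold, and let $W$ be the connected sum of $P\times[0,\infty)$ with a sequence of copies of $S^n\times S^n$ going out the end. Then $\BDiff_\partial(W)$ is acyclic.
\item Let $L$ be the two-ended connected sum of copies of $S^3\times S^3$ indexed by $\mathbb Z$, and let $\Gamma\subset\Diff(L)$ be the subgroup preserving the orientation and both ends. Then $H^*(\mathrm B\Gamma;\mathbb Q)$ is an exterior algebra, with one generator of degree $|c|-5$ for each monomial $c\in\mathbb Q[p_1,p_2,e]$ of degree $|c|\geq6$.
\end{enumerate}
\end{bigcor}

For $2n=2$, the manifold $W_\infty$ is the Loch Ness monster surface and (i) is false. Its mapping class group is not perfect, by Domat and Dickmann \cite{Domat}. Its homology is uncountable in every positive degree, by Palmer--Wu \cite{PW2}, although the compactly supported classes vanish in it with field coefficients \cite{PW3}. Stable homology has also been realised by countable groups of asymptotically rigid mapping classes, in dimensions two and three \cite{FK,ABFPW}. In high dimensions, automorphisms of open manifolds have been studied when the ends are tame, for instance by Cardim \cite{Cardim}. We know of no earlier computation of the homology of $\BDiff(W)$ for high-dimensional manifolds of infinite genus.

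\section{Preliminaries on proper connectivity}

\subsection{Conventions}
Manifolds are smooth and second countable, and their boundaries may be non-compact. Collars and the smoothing of corners are suppressed. A family of subsets is \emph{proper} if it is locally finite. A map is $n$-coconnected if its homotopy fibres are $(n-1)$-truncated.

For $\theta\colon B\to\BO$, a \emph{$\theta$-structure} is a lift of the stable tangent bundle, and $\Str^\theta(W)$ is the space of these. A \emph{$\theta$-embedding} is a codimension zero embedding together with a homotopy between the given structure and the pulled back one. Since the structures are stable, $\theta$-bordisms can be reversed. For a $(2n-1)$-dimensional $\theta$-manifold $Y$, put
\[
\cM^\theta(Y)=\textstyle\bigsqcup_{[W]}\Str^\theta_\partial(W)\hq\Diff_\partial(W),
\]
where $W$ runs over the manifolds with boundary $Y$, up to diffeomorphism relative to $Y$. We regard $Y$ as incoming, so a bordism $Y\rightsquigarrow Y'$ induces a gluing map $\cM^\theta(Y')\to\cM^\theta(Y)$. The map $\BO(2n)\to\BO$ is $2n$-connected. Hence stable bundle data over complexes of dimension at most $n$ can be destabilised, and $n$-connectedness over $B$ and over $B\times_{\BO}\BO(2n)$ are equivalent.

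Until the end of \S\ref{sec:acyclic} we fix $2n\geq6$ and an $n$-coconnected $\theta$, with $B$ connected and with countable homotopy groups. Coconnectedness has two consequences.
\begin{enumerate}[label=(C\arabic*)]
\item The space of extensions of a $\theta$-structure over an $n$-cell is empty or contractible. Over a cell of larger dimension it is contractible.
\item The map $\pi_n(B)\to\pi_n(\BO)$ is injective. So an $n$-sphere with trivial normal bundle in a $\theta$-manifold is null-homotopic in $B$.
\end{enumerate}

\subsection{Properly connected spaces}
\begin{dfn}
A locally finite complex $X$ with a map to $B$ is \emph{properly $m$-connected} if the following holds. Let $(A,A_0)$ be a countable, locally finite CW pair of relative dimension at most $m$. Let $A_0\to X$ be a proper map, and let $A\to B$ extend the composite $A_0\to B$. Then $A_0\to X$ extends to a proper map $A\to X$ which lifts $A\to B$ up to homotopy relative to $A_0$.
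\end{dfn}

By induction over skeleta, it suffices to check this when $(A,A_0)$ is a countable disjoint union of pairs $(D^k,S^{k-1})$ with $k\leq m$. A properly $m$-connected space is non-compact and is $m$-connected over $B$. Conversely, suppose that $X\to B$ is $m$-connected. Then $X$ is properly $m$-connected if it has a cofinal sequence of neighbourhoods of infinity which are $m$-connected over $B$. It is also properly $m$-connected if it agrees over $B$, outside compact sets, with a properly $m$-connected space.

\begin{lem}\label{lem:cells}
Let $X$ be obtained from $X'$ by attaching a proper family of cells of dimension at least $m$. If $X'$ is properly $m$-connected, then so is $X$. If $X$ is properly $(m-1)$-connected, then so is $X'$.
\end{lem}
\begin{proof}
A proper map to $X$ from a complex of dimension less than $m$ can be properly deformed into $X'$, relative to any subcomplex that already maps there. For the first claim apply this to the spheres of a lifting problem. For the second apply it to the discs of a solution in $X$.
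\end{proof}

\begin{lem}\label{lem:duals}
Let $W$ be a properly $n$-connected $2n$-dimensional $\theta$-manifold. Then $W'$ is properly $n$-connected in each of the following cases.
\begin{enumerate}
\item $W'$ is the complement of a tubular neighbourhood of a proper neat embedding $z\colon J\times D^n\to W$. Moreover there is a proper family of framed $n$-spheres $b_j\subset W$, such that $b_j$ meets $z$ transversely in a single point, which lies on the $j$-th disc.
\item $W'$ is the complement of the interiors of a proper family of disjoint copies of $W_{1,1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Given a lifting problem for $W'$, solve it in $W$ and make the solution transverse to $z$. Only discs of dimension $n$ can meet $z$, each in finitely many points. At a point on the $j$-th disc of $z$, replace a small normal disc by a tube along an arc in the $j$-th disc, capped off by the punctured sphere $b_j$. This removes the intersection and preserves properness. It alters the solution by a conjugate of $\pm[b_j]$, which is trivial in $B$ by (C2). We can then push the solution into $W'$.

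For (ii), note that $W_{1,1}$ is a regular neighbourhood of two framed spheres $a,b$ meeting in one point. Remove intersections with $a$ in the same way, using parallel copies of $b$, and vice versa.
\end{proof}

\begin{lem}\label{lem:gluing}
Let $X$ be a manifold obtained from a finite or infinite sequence of manifolds $X_1,X_2,\dots$ by gluing $X_j$ to $X_{j+1}$ along a union $Y_j$ of boundary components. If each $X_j$ is properly $n$-connected and each $Y_j$ is properly $(n-1)$-connected, then $X$ is properly $n$-connected.
\end{lem}
\begin{proof}
Choose $\rho\colon X\to\mathbb R$ with $\rho(X_j)\subset[j-1,j]$, equal to $j$ on $Y_j$, and with no other integer values. The case of $0$-cells is clear. Consider a lifting problem given by a proper map $f$ from a union of $(k-1)$-spheres $S_i$, with $1\leq k\leq n$, and take $f$ transverse to the $Y_j$. Let $A_i$ be the mapping cylinder of $\rho f$, regarded as a map from $S_i$ to the convex hull of its image. It is contractible, so we may use it in place of the disc bounded by $S_i$.

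The part of $\bigsqcup_iA_i$ over an integer $j$ is a union of cones of dimension at most $n-1$, so it lifts properly to $Y_j$. The part over $[j-1,j]$ has dimension at most $n$, so the lift extends to a proper map from it to $X_j$. The union of these maps is proper, because the family $(X_j)$ is.
\end{proof}

\subsection{Saturated manifolds and handles}
\begin{dfn}\label{dfn:saturated}
Put $G=\N\times W_{1,1}$. A $2n$-dimensional $\theta$-manifold is \emph{saturated} if it is properly $n$-connected and its interior contains a copy of $G$ which is closed in the manifold. Let $\cN(Y)=\cN^\theta(Y)\subset\cM^\theta(Y)$ be the union of the components of saturated manifolds.
\end{dfn}

\begin{lem}\label{lem:handles}
Let the $\theta$-manifold $W$ be obtained from $W'$ by attaching a proper family of handles of index $k\geq n$. If $W'$ is saturated then so is $W$. If $k>n$, the converse holds.
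\end{lem}
\begin{proof}
Use Lemma \ref{lem:cells}. For the converse, the cocores have dimension less than $n$, so the $n$-dimensional spine of $G$ can be moved off them.
\end{proof}

An \emph{elementary bordism of index $k$} from a $\theta$-manifold $X$ is a $\theta$-manifold obtained from $X\times[0,1]$ by attaching a proper family of $k$-handles to the interior of $X\times\{1\}$. We use two standard facts. Their proofs are local, and so apply to proper families.
\begin{enumerate}[label=(H\arabic*)]
\item Every bordism which is trivial over the boundary, compact or not, is a composite of elementary bordisms of increasing index; one reads this off a smooth triangulation. Any finite composite of elementary bordisms can be reordered in this way without changing the indices that occur.
\item Let $W$ be a $2n$-dimensional $\theta$-manifold, and let $X\to B$ be obtained from $W\to B$ by attaching a proper family of cells of dimension at most $n$. Then the cells can be realised as handles of a $\theta$-bordism from $W$, as in the proof of \cite[Theorem 1.2]{Wall}. The outgoing boundary is $n$-connected over $B$ if $X$ is. By Lemma \ref{lem:cells}, it is properly $n$-connected if $X$ is.
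\end{enumerate}

\section{The classification of saturated manifolds}

The aim of this section is the degree zero part of Theorem \ref{thmB}.

\begin{thm}\label{thm:connected}
For every $Y$, the space $\cN(Y)$ is non-empty and path connected.
\end{thm}

The proof uses the following uniqueness statement.

\begin{lem}\label{lem:unknot}
Let $W$ be a properly $n$-connected $2n$-dimensional $\theta$-manifold, and let $k\leq n$. Any two elementary bordisms of index $k$ from $W$, with handles indexed by the same set $J$, are isomorphic relative to $W$.
\end{lem}
\begin{proof}
As $B$ is connected, the $\theta$-structure on a handle is unique up to homotopy and reflection. This settles $k=0$. For $k\geq1$, it lets us regard the two attaching maps as proper $\theta$-embeddings $e,e'$ of the same $\theta$-manifold $J\times S^{k-1}\times D^{2n-k+1}$. The lifting property for $J\times S^{k-1}\times[0,1]$ gives a proper homotopy between their cores, covered by bundle maps compatible with the $\theta$-structures. By the Smale--Hirsch theorem and general position, each $e_j$ is isotopic to $e'_j$ through $\theta$-embeddings, and the tracks of these isotopies form a proper family.

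It remains to realise the isotopies ambiently. Since $k+(k-1)<2n$, we may assume that the track of the $j$-th core misses the cores of $e_i$ and $e_i'$ for all $i\neq j$. After shrinking normal discs, the same holds for the thickened spheres. Each track meets only finitely many others. So we can partition $J$ into finite sets $J_1,J_2,\dots$ such that tracks indexed by $J_a$ and $J_b$ are disjoint when $|a-b|\geq2$. Within each $J_a$, extend the isotopies one after another, with supports near their tracks. Do this first for all even $a$ at once, and then for all odd $a$. In each of the two rounds the supports form a proper family of disjoint compact sets, so we obtain an ambient isotopy carrying $e$ to $e'$.
\end{proof}

Thus an elementary bordism $W\rightsquigarrow X$ as in the lemma is \emph{trivial}, meaning that its handles are attached in the standard way inside a proper family of discs. It then embeds in $W\times[0,2]$, and its complement is an elementary bordism $X\rightsquigarrow W$ of index $k+1$. If $k=n$, then $X$ is the connected sum $W\#_J(S^n\times S^n)$. This is properly $n$-connected, by two applications of Lemma \ref{lem:cells}.

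\begin{proof}[Proof of Theorem \ref{thm:connected}]
\emph{Existence.} Take $B$ to be a countable CW complex, with an exhaustion by finite subcomplexes $B_i$, and let $B^{\mathrm{tel}}=\bigcup_iB_i\times[i,\infty)$. This complex is locally finite. It is properly $n$-connected, since each subspace $B^{\mathrm{tel}}\cap(B\times[i,\infty))$ is equivalent to $B$. The structure map of $Y\times[0,\infty)$ lifts to a proper cellular map to $B^{\mathrm{tel}}$, by using a sufficiently large proper function as second coordinate. The relative $n$-skeleton of its mapping cylinder is properly $n$-connected, by Lemma \ref{lem:cells}. Now (H2) gives a properly $n$-connected manifold $W$ with boundary $Y$, and $W\#_\N(S^n\times S^n)$ is saturated.

\emph{Absorption.} Let $W$ be saturated. Replacing the components of $G\subset W$ by discs gives a $\theta$-manifold $W_0$, which is properly $n$-connected by Lemmas \ref{lem:duals}(ii) and \ref{lem:cells}. By (C1) we have $W\cong W_0\#_\N(S^n\times S^n)$ as $\theta$-manifolds. So Lemma \ref{lem:unknot} gives, for every countable $J$,
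\begin{equation}\label{eq:absorb}
W\#_J(S^n\times S^n)\cong W_0\#_{\N\sqcup J}(S^n\times S^n)\cong W .
\end{equation}

\emph{Uniqueness.} Let $W,W'\in\cN(Y)$. The manifold $(W\cup_Y\overline{W'})\times[0,\infty)$ is a $\theta$-bordism from $W$ to $W'$ relative to $Y$. Suppose that for some $k<n$ there is such a bordism whose handles all have index in $[k,2n+1-k]$; this holds for $k=0$ by (H1). Its first elementary piece $W\rightsquigarrow X$, of index $k$, is trivial. So there is an elementary bordism $X\rightsquigarrow W$ of index $k+1$. Reversing it gives an elementary bordism $W\rightsquigarrow X$ of index $2n-k$, which we substitute for the first piece.

Reorder the handles, turn the bordism upside down, and do the same at $W'$. All indices now lie in $[k+1,2n-k]$. By induction we reach a bordism with handles of index $n$ and $n+1$ only. Its middle level is isomorphic both to $W\#_J(S^n\times S^n)$ and to $W'\#_{J'}(S^n\times S^n)$, for some $J$ and $J'$. Hence $W\cong W'$ by \eqref{eq:absorb}.
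\end{proof}

\section{Acyclicity}\label{sec:acyclic}

\begin{thm}\label{thm:acyclic}
For every $Y$ and every $q\geq1$, we have $H_q(\cN(Y);\mathbb Z)=0$.
\end{thm}

We argue by induction on $q$, for all $Y$ at once. Throughout this section we fix $q\geq1$ and assume that
\begin{equation}\label{eq:IH}
\widetilde H_i(\cN(Y))=0\quad\text{for all $Y$ and all $i<q$.}
\end{equation}
For $q=1$ this is Theorem \ref{thm:connected}. Write $h(Y)=H_q(\cN(Y))$.

\subsection{Local choices}
Let $Q_1,\dots,Q_r$ be $\theta$-manifolds of one of two kinds. Either each is a copy of $G$ with some $\theta$-structure, or they are proper families of $k$-handles on $Y$, with $k\leq n$ and with disjoint attaching regions. For $S\subset\{1,\dots,r\}$ put $Q_S=\bigsqcup_{v\in S}Q_v$.

Let $X_S$ be the moduli space of $\theta$-manifolds with boundary $Y$, equipped with a proper $\theta$-embedding of $Q_S$, relative to the attaching regions, whose complement is saturated. Families are required to be locally trivial as families of pairs; we do not assume that proper isotopies extend to ambient ones. Thus $X_S\simeq\cN(Y_S)$, where $Y_S$ is the boundary of the complement. By Lemma \ref{lem:handles}, forgetting embeddings makes $S\mapsto X_S$ into a cube with $X_\emptyset=\cN(Y)$.

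Let $K$ be a finite simplicial complex with vertices $1,\dots,r$. Let $K_v$ be the closed star of $v$ in the barycentric subdivision, and put $K_S=\bigcap_{v\in S}K_v$. Let $E\to K$ be the bundle classified by a map $f\colon K\to\cN(Y)$.

\begin{lem}\label{lem:cube}
Suppose given fibrewise proper embeddings $e_v\colon K_v\times Q_v\to E|_{K_v}$, relative to the attaching regions, such that $e_v$ is a $\theta$-embedding over the vertex $v$. Suppose that over each $K_S$ the embeddings $(e_v)_{v\in S}$ are disjoint and form a locally trivial family with saturated complements. Then $f_*H_q(K)$ is contained in the sum of the images of the maps $H_q(X_v)\to h(Y)$.
\end{lem}
\begin{proof}
As $K_v$ is contractible, $e_v$ refines to a family of $\theta$-embeddings. We obtain compatible lifts $K_S\to X_S$ of $f$. So $f$ factors as
\[
K\simeq\hocolim_{S\neq\emptyset}K_S\longrightarrow\hocolim_{S\neq\emptyset}X_S\longrightarrow X_\emptyset .
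\]
The homology spectral sequence of the middle term has $E^1_{p,i}=\bigoplus_{|S|=p+1}H_i(X_S)$. By \eqref{eq:IH}, the row $i=0$ is the chain complex of a simplex, and the rows $0<i<q$ vanish. Hence $\bigoplus_vH_q(X_v)$ surjects onto $H_q$ of the middle term.
\end{proof}

We will also need to thin out sequences of compact sets.

\begin{lem}\label{lem:thin}
Let $E\to K$ be a bundle with fibre $W$, with trivialisations over compact subsets $L_1,\dots,L_m\subset K$. For each $a$ let $(C_{a,i})_{i\in\N}$ be a proper sequence of compact subsets of $W$, and regard $L_a\times C_{a,i}$ as a subset of $E$. After passing to subsequences, there is a proper family of disjoint compact sets $\widehat C_{a,i}\subset W$ with the following property. For every $b$, in the trivialisation over $L_b$, the set $C_{a,i}$ stays in the interior of $\widehat C_{a,i}$ over all of $L_a\cap L_b$.
\end{lem}
\begin{proof}
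Let $\widehat C_{a,i}$ be a small compact neighbourhood of the union, over all $b$, of the sets swept out by $C_{a,i}$. Since the sets $L_a\cap L_b$ are compact, $\widehat C_{a,i}$ leaves every compact set as $i\to\infty$. Now choose the subsequences inductively, cycling through the values of $a$.
\end{proof}

\subsection{Splitting off genus}
\begin{prop}\label{prop:genus}
The group $h(Y)$ is generated by classes carried by bundles of the form $E'\cup(K\times G)$, where $K$ is a finite simplicial complex and $E'\to K$ is a bundle of saturated manifolds with boundary $Y\sqcup\partial G$.
\end{prop}
\begin{proof}
Every class is carried by a bundle $E\to K$ over a finite simplicial complex. Trivialise $E$ over each $K_v$, and choose a proper embedding of $G$ in the fibre. Apply Lemma \ref{lem:thin} to these sequences of copies of $W_{1,1}$. Of the copies that remain for $v$, use every second one to define $e_v$, and give $Q_v=G$ the $\theta$-structure induced over $v$.

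Over $K_S$, in the trivialisation belonging to any $v\in S$, all the copies move inside a proper family of disjoint compact sets. So they are disjoint, and isotopy extension in each compact set shows that they form a locally trivial family. The complement is properly $n$-connected by Lemma \ref{lem:duals}(ii), and it contains the unused copies. Now apply Lemma \ref{lem:cube}.
\end{proof}

\subsection{Disjunction in chambers}
A \emph{cut system} in a $2n$-manifold $W$ is a neat two-sided hypersurface $\Sigma$, closed as a subset and with compact components, which cuts $W$ into compact pieces. We call these pieces \emph{chambers}.

Let $V_1,\dots,V_s$ be manifolds of dimension $k\leq n$, and let $Q'_v=V_v\times D^{2n-k}$. Fix proper embeddings $e^0_v\colon Q'_v\to W$ which send the sets $\partial V_v\times D^{2n-k}$ disjointly into $\partial W\setminus\Sigma$, and the rest into the interior. Suppose that each $e_v^0$ is transverse to $\Sigma$, and meets it in the product of a hypersurface of $V_v$ with $D^{2n-k}$.

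For $S\subset\{1,\dots,s\}$, let $\Emb_\Sigma(Q'_S,W)$ be the space of embeddings of $Q'_S$ which agree with the $e_v^0$ on $\partial V_v\times D^{2n-k}$ and \emph{respect} $\Sigma$. By this we mean that they are transverse to $\Sigma$, and send each point into the same component of $\Sigma$, or the same open chamber, as $e^0_v$ does. Such embeddings are automatically proper.

\begin{lem}\label{lem:disjunction}
\leavevmode
\begin{enumerate}
\item Every family in $\Emb_\Sigma(Q'_S,W)$ parametrised by a disc is trivial as a family of pairs.
\item If $s\geq3$, the cube $S\mapsto\Emb_\Sigma(Q'_S,W)$ is $0$-cartesian. That is, the map from its initial vertex to the homotopy limit of the other vertices is surjective on path components.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), apply isotopy extension in each component of $\Sigma$, and then in each chamber relative to its boundary.

For (ii) we use \cite[Theorem B]{GK}, which says the following. Let $N$ be a manifold of dimension $d\geq4$, and let $s\geq2$. Let $R_1,\dots,R_s$ be compact manifold triads of handle dimension at most $p$ relative to $\partial_0R_v$, and let the $\partial_0R_v$ be disjointly embedded in $\partial N$. Then the cube $S\mapsto\Emb(R_S,N)$ is $(3-d+s(d-p-2))$-cartesian.

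Restriction to $\Sigma$ is a fibration from our cube to a product of such cubes, one for each component of $\Sigma$, with $d=2n-1$ and $p=n-1$. Each factor is $(4-2n+s(n-2))$-cartesian. Over a point of the initial vertex of this product, the cube of fibres is again a product of such cubes, one for each chamber, with $d=2n$ and $p=n$. Each factor is $(3-2n+s(n-2))$-cartesian. Both numbers are at least $n-3\geq0$. Arbitrary products of $0$-cartesian cubes are $0$-cartesian, so the claim follows from \cite[Propositions 1.6 and 1.18]{Goodwillie}.
\end{proof}

\subsection{Splitting off handles}
\begin{prop}\label{prop:handles}
Let $M\colon Y\rightsquigarrow Y'$ be an elementary bordism of index $k\leq n$. Then the gluing map $M_*\colon h(Y')\to h(Y)$ is surjective.
\end{prop}
\begin{proof}
The map is defined by Lemma \ref{lem:handles}. By Proposition \ref{prop:genus}, it suffices to treat a class carried by a bundle $E=E'\cup(K\times G)$. Let $1,\dots,r$ be the vertices of $K$, and let $J\times D^k\times D^{2n-k}$ be the handles of $M$. Choose disjoint discs $D_1,\dots,D_r\subset D^{2n-k}$, and put $Q_v=J\times D^k\times D_v$. Each map $X_v\to X_\emptyset$ is then equivalent to gluing on $M$. So it suffices to construct embeddings $e_v$ as in Lemma \ref{lem:cube}. We do this over the skeleta of $K$.

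\smallskip\noindent\emph{Step 1: cuts.}
Let $W'$ be the fibre of $E'$. Choose a proper smooth function $W'\to[0,\infty)$ which is constant on each attaching region of $M$ and on each component of $\partial G$. A divergent sequence of common regular values of this function and of its restriction to $\partial W'$ gives a cut system which avoids those sets.

Trivialise $E'$ over each closed simplex $\alpha$ of $K$, and transfer this cut system to $E'|_\alpha$. Thin out these sequences of hypersurfaces by Lemma \ref{lem:thin}, and call the results $\Sigma^\alpha$. For a simplex $\sigma$, put
\[
\Sigma(\sigma)=\textstyle\bigcup_{\alpha\supset\sigma}\Sigma^\alpha|_\sigma .
\]
This is a family of cut systems over $\sigma$. Its components move in disjoint compact sets, so we can choose a trivialisation of the pair $(E'|_\sigma,\Sigma(\sigma))$ relative to $\partial W'$. If $\sigma'$ is a face of $\sigma$, then $\Sigma(\sigma)\subset\Sigma(\sigma')$ over $\sigma'$. For an edge $\{v,w\}$, the chosen trivialisation and the identity of $G$ give a diffeomorphism $t_{vw}\colon E_v\to E_w$ between the fibres.

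\smallskip\noindent\emph{Step 2: vertices.}
For $w=1,\dots,r$ in turn, we construct a proper framed embedding $z_w\colon J\times D^k\to E_w$. It will be the core of a $\theta$-embedding of $Q_w$ relative to the attaching region, and it will satisfy:
\begin{enumerate}[label=(\alph*)]
\item $z_w$ is disjoint from $t_{vw}z_v$ for every edge $\{v,w\}$ with $v<w$.
\end{enumerate}
Once $z_w$ is constructed, we perturb it to be transverse to $\Sigma(w)$, to $\partial G$, and to the finitely many embeddings $t_{ww'}^{-1}t_{vw'}z_v$ with $v<w<w'$. This ensures that at each later vertex the transported cores are transverse to one another.

Since $E'_w$ is properly $n$-connected, the cores of $Q_w$ can be mapped properly into $E'_w$ over $B$, relative to their boundaries. Apply the Smale--Hirsch theorem to each disc, in a small neighbourhood of its image. This gives a proper framed immersion which induces the correct $\theta$-structure. If $k<n$, general position completes the construction.

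Suppose that $k=n$. Assign distinct components $G_{v,j}$ of $G$ to the pairs $(v,j)\in\{1,\dots,r\}\times J$, leaving infinitely many components unassigned. Let $a_{v,j},b_{v,j}\subset G_{v,j}$ be the two framed spheres meeting in one point. In addition to (a), we arrange:
\begin{enumerate}[label=(\alph*),start=2]
\item $z_w$ meets $G$ only in components $G_{v,j}$ with $v\leq w$, and it misses $b_{v,j}$ for $v<w$. It meets $b_{w,j}$ transversely in a single point, which lies on the $j$-th disc.
\end{enumerate}
First form the connected sum of the $j$-th immersed disc with $a_{w,j}$, along a proper family of generic arcs. Then (b) holds. In general position, each disc has finitely many double points, and finitely many intersections with the cores $t_{vw}z_v$. We remove these by Norman's trick \cite{Norman}.

Consider a point where $z_w$ meets the $j$-th disc of $t_{vw}z_v$. Join it, by an arc in that disc, to a fresh parallel copy of $b_{v,j}$. Choose the arc to avoid $b_{v,j}$ itself, all other intersection points and all other arcs. Then tube $z_w$ into the parallel copy along the arc. This removes the point. The tube misses the other transported cores by the choice of arc, and the parallel copy misses them by (b) for those cores. After all such points are gone, remove the double points of $z_w$ in the same way, using arcs in $z_w$ and parallel copies of the $b_{w,j}$.

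These moves preserve (b). They are connected sums with framed spheres, so the discs stay framed, and the $\theta$-structure is correct by (C1). They preserve properness, because in each round a disc is altered only near the finitely many discs that it meets, and near their dual spheres.

In both cases, thicken the $z_w$ to embeddings $e_w\colon Q_w\to E_w$. We do this so thinly that the disjointness statements persist, and so that $e_w$ meets $\Sigma(w)$ and $\partial G$ in unions of normal discs.

\smallskip\noindent\emph{Step 3: higher simplices.}
We now extend $e_v$ over $K_v$. The part of $e_v$ inside $G$ is kept constant. Over each simplex $\sigma$, we require the remaining part $Q'_v$ to respect $\Sigma(\sigma)$, with reference to its position over the vertex $v$.

Over an edge $\{v,w\}$, take $e_v$ and $e_w$ to be constant in the trivialisation of Step 1. They are disjoint by (a). In particular, adjacent vertices have disjoint embeddings inside $G$.

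Let $\sigma$ be a simplex with vertex set $S$, where $|S|\geq3$, and suppose that the extension has been made over $\partial\sigma$. There it respects $\Sigma(\sigma)$, which is contained in the cut systems of the faces. Use the trivialisation over $\sigma$ from Step 1. For $\emptyset\neq S'\subsetneq S$, the space $K_{S'}\cap\partial\sigma$ is the nerve of the poset of proper subsets of $S$ containing $S'$. So the data over $\partial\sigma$ are exactly a point of
\[
\holim_{\emptyset\neq S'\subsetneq S}\Emb_{\Sigma(\sigma)}(Q'_{S'},W').
\]
In the same way, data over $\sigma$ are a point of the homotopy limit over all non-empty $S'\subset S$, which is equivalent to $\Emb_{\Sigma(\sigma)}(Q'_S,W')$. Restriction from the second homotopy limit to the first is a fibration. It is surjective on path components by Lemma \ref{lem:disjunction}(ii), and hence surjective. This gives the extension over $\sigma$.

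\smallskip\noindent\emph{Step 4: conclusion.}
Over $K_S$ the embeddings $(e_v)_{v\in S}$ are disjoint. They form a trivial family over each cell $K_S\cap\sigma$ by Lemma \ref{lem:disjunction}(i), and so a locally trivial family over $K_S$. If $k<n$, the complements are saturated by Lemma \ref{lem:handles}. If $k=n$, nothing has moved inside $G$, so in every fibre the spheres $b_{v,j}$ with $v\in S$ are dual to the cores. The complements are then properly $n$-connected by Lemma \ref{lem:duals}(i), and they contain the unassigned components of $G$. Thus Lemma \ref{lem:cube} applies.
\end{proof}

\subsection{The swindle}
\begin{proof}[Proof of Theorem \ref{thm:acyclic}]
Choose $W\in\cN(Y)$ and decompose it as in (H1). Let $C\colon Y\rightsquigarrow Y'$ be the composite of the elementary bordisms of index at most $n$. Then $C_*\colon h(Y')\to h(Y)$ is surjective by Proposition \ref{prop:handles}. The manifold $C$ is saturated by Lemma \ref{lem:handles}. It is built from $Y'$ by attaching handles of index at least $n$, so $Y'$ is properly $(n-1)$-connected by Lemma \ref{lem:cells}. By Lemma \ref{lem:gluing}, gluing saturated manifolds along copies of $Y'$ gives saturated manifolds.

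By Theorem \ref{thm:connected} there are saturated bordisms $R\colon Y'\rightsquigarrow Y'$ and $T\colon Y'\rightsquigarrow Y'\sqcup Y'$. By the same theorem, a saturated bordism is determined up to isomorphism by its boundary. In particular
\[
C\cup R\cong C,\qquad R\cup T\cong T .
\]
By the first isomorphism, it suffices to show that $R_*\colon h(Y')\to h(Y')$ is zero.

Let $\mu\colon\cN(Y')\times\cN(Y')\to\cN(Y')$ be the map which glues two manifolds to the outgoing boundary of $T$. Filling one of the two slots with a fixed manifold leaves a saturated bordism $Y'\rightsquigarrow Y'$, which is isomorphic to $R$. By \eqref{eq:IH} and the K\"unneth theorem, $H_q(\cN(Y')\times\cN(Y'))=h(Y')\oplus h(Y')$. Therefore $\mu_*(x,y)=R_*x+R_*y$.

Now define $\Phi\colon\cN(Y')\to\cN(Y')$ by the infinite gluing
\[
\Phi(V)=\mu(V,\mu(V,\mu(V,\cdots))).
\]
That is, we glue a sequence of copies of $T\cup V$ end to end. The result is saturated by Lemma \ref{lem:gluing}. The construction is defined on moduli spaces, since $\Diff_\partial(V)$ acts diagonally and continuously on the infinite union. By construction $\Phi\simeq\mu\circ(\mathrm{id},\Phi)$, so
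\[
\Phi_*=R_*+R_*\Phi_* .
\]
On the other hand $\Phi$ factors through $\mu$, and $R\cup T\cong T$, so $R_*\Phi_*=\Phi_*$. Hence $R_*=0$, and $h(Y)=0$. This completes the induction.
\end{proof}

Theorems \ref{thm:connected} and \ref{thm:acyclic} together prove Theorem \ref{thmB}.

\section{Bordism-ends and the scanning map}

\subsection{Tangential structures on ends}
In this subsection $\theta\colon B\to\BO$ is arbitrary, and we omit it from the notation when it is the identity. Let $\Bord^\theta$ be the $\infty$-category of closed $(2n-1)$-dimensional $\theta$-manifolds and compact bordisms. We need a relative version of Mezher's description of the moduli space of all manifolds.

\begin{lem}\label{lem:ind}
For a closed $\theta$-manifold $P$, compact exhaustions give an equivalence $\cM^\theta(P)\simeq(\PShN(\Bord^\theta)_{P/})^\simeq$.
\end{lem}
\begin{proof}
For $P=\emptyset$ and no tangential structure this is proved in \cite{Mezher}, and the same steps apply. By isotopy extension, the mapping space in $\Bord^\theta_{P/}$ between bordisms $N$ and $N'$ is the space $\Emb^\theta_P(N,N')$ of $\theta$-embeddings relative to $P$. By \cite[Lemmas 2.3 and 2.6]{Mezher}, an object of $\PShN(\Bord^\theta)_{P/}$ is the colimit of a sequence in $\Bord^\theta_{P/}$. It is therefore presented by a compact exhaustion $(N_i)$ of a $\theta$-manifold $U$ with boundary $P$. The mapping spaces are
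\[
\lim_i\colim_j\Emb^\theta_P(N_i,N'_j)\simeq\Emb^\theta_P(U,U').
\]
Finally, the space of isotopy-invertible embeddings is equivalent to the space of diffeomorphisms. This is \cite[Lemma 3.6]{Mezher}, which builds on an argument of Agol, and whose proof takes place away from $P$.
\end{proof}

So there is a map $\cM^\theta(P)\to\cE^\theta$, whose fibre over $Z$ is $\Map(P,Z)$. For $Z=\colim_iP_i$, the category $\Bord^\theta_{/Z}=\colim_i\Bord^\theta_{/P_i}$ is weakly contractible. Quillen's Theorem A then shows that $\Bord^\theta$ and $\PShN(\Bord^\theta)$ have the same classifying space. This defines the \emph{scanning map}
\[
\cE^\theta\longrightarrow|\PShN(\Bord^\theta)|\simeq|\Bord^\theta|\simeq\Omega^{\infty-1}\MT\theta ,
\]
naturally in $\theta$. The last equivalence is the main theorem of \cite{GMTW}.

From now on, for a manifold $U$ with compact boundary $P$, we write $N_i$ for a compact exhaustion of $U$ with $P\subset N_0$. We write $U_i$ for the closure of $U\setminus N_i$, and $P_i=\partial U_i$.

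\begin{lem}\label{lem:germs}
Let $Z\in\cE$ be the bordism-end of $U$. The fibre of $\cE^\theta\to\cE$ over $Z$ is the space $\mathcal G=\colim_i\Str^\theta(U_i)$ of germs of $\theta$-structures, naturally in $\theta$.
\end{lem}
\begin{proof}
A structure on $U_i$ lifts the sequence $P_i\rightsquigarrow P_{i+1}\rightsquigarrow\cdots$ to $\Bord^\theta$. This gives a natural map from $\mathcal G$ to the fibre.

A point of the fibre is the end of a $\theta$-manifold $U'$, together with an identification of its underlying end with $Z$. The resulting morphism $\partial U'\to Z$ is represented by a bordism $C\colon\partial U'\rightsquigarrow P_i$. By Lemma \ref{lem:ind}, the identification comes from a diffeomorphism $U'\cong C\cup U_i$. So our map is surjective on components.

Let $\ell,\ell'$ be structures on $U_0$. The space of morphisms between the corresponding ends which lie over $\mathrm{id}_Z$ is
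\[
\lim_i\colim_j\Str^\theta(U_i\cap N_j;\ \ell|_{P_i},\ell'|_{P_j}).
\]
The inner colimit is the fibre over $\ell'$ of the map $\Str^\theta(U_i;\ell|_{P_i})\to\mathcal G$. The space $\Str^\theta(U_i;\ell|_{P_i})$ is the fibre over $\ell$ of the restriction $\Str^\theta(U_0)\to\Str^\theta(U_0\cap N_i)$, so its limit over $i$ is contractible. The displayed space is therefore the space of paths from $\ell$ to $\ell'$ in $\mathcal G$. Hence our map is fully faithful as well.
\end{proof}

\subsection{Compact supports}
We use the following theorem of Galatius and Randal-Williams \cite[Theorem 1.5]{GRW17}, stated for $n$-coconnected $\theta$ with $B$ connected. Let $P,P'$ be closed $\theta$-manifolds with $P'\neq\emptyset$. Let $\cF\subset\Bord^\theta(P,P')$ be the space of bordisms which are $n$-connected over $B$, and suppose that it is non-empty. Stabilise $\cF$ by repeatedly forming the boundary connected sum with $W_{1,1}$ at one component of $P'$; by (C1) there is no choice of $\theta$-structure in this. Then the map from the colimit to the path space $\Map_{|\Bord^\theta|}(P,P')$ is acyclic. (The reference takes $P=\emptyset$, and one reduces to this by regarding $P$ as outgoing.)

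For $Z\in\cE^\theta$, let $\cF(P,Z)\subset\Map(P,Z)$ be the union of the components for which the corresponding manifold with boundary $P$ is $n$-connected over $B$.

\begin{prop}\label{prop:compact}
Let $\theta$ be $n$-coconnected with $B$ connected. Let $U$ be a $\theta$-manifold with compact boundary $P$ and bordism-end $Z$. Suppose that $U$ is $n$-connected over $B$ and contains a closed copy of $G$. Then $\cF(P,Z)\to\Map_{|\Bord^\theta|}(P,Z)$ is acyclic.
\end{prop}
\begin{proof}
Take the $N_i$ connected. Let $N_i\to B_i\to B$ be the factorisation into an $n$-connected and an $n$-coconnected map, and let $\theta_i\colon B_i\to\BO$ be the composite with $\theta$. Then $\colim_iB_i\simeq B$. Since bordisms are compact, it follows that
\[
\colim_i\Bord^{\theta_i}(P,P_i)\simeq\Map(P,Z),\qquad\colim_i|\Bord^{\theta_i}|\simeq|\Bord^\theta| .
\]
Let $\cF_i\subset\Bord^{\theta_i}(P,P_i)$ consist of the bordisms which are $n$-connected over $B_i$.

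We first make an observation. Suppose that $N$ and $N'$ have the same boundary and are $n$-connected over $B_i$, and that we glue the same manifold $C$ to both. Then $N\cup C$ and $N'\cup C$ both map $n$-connectedly to the pushout $B_i\cup C$. So if one of them is $n$-connected over $B_j$ for some $j\geq i$, or over $B$, then so is the other. Taking $N=N_i$, we see that gluing defines maps $\cF_i\to\cF_{i+1}$, and that $\colim_i\cF_i$ is a union of components of $\cF(P,Z)$.

We claim that it is all of $\cF(P,Z)$. Let $N'\colon P\rightsquigarrow P_i$ be a $\theta_i$-bordism such that $N'\cup U_i$ is $n$-connected over $B$. Let $A$ be the $n$-skeleton of $N_i$ relative to $P_i$. There is a map $g\colon A\cup U_i\to N'\cup U_i$ over $B$ extending the identity of $U_i$. It is $(n-1)$-connected, since both sides are $n$-connected over $B$. So the relative $(n-1)$-skeleton of $(N',P_i)$ lifts along $g$ up to homotopy.

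Put $C_j=U_i\cap N_j$. By compactness, for large $j$ the map $g$ restricts to a map $A\cup C_j\to N'\cup C_j$ over $B_j$, along which that skeleton still lifts. This restriction is surjective on $\pi_k$ for $k<n$, and its source is $n$-connected over $B_j$. Hence $N'\cup C_j\in\cF_j$, which proves the claim.

It follows that every homotopy fibre $F$ of the map in the statement is a colimit of homotopy fibres $F_i$ of the maps $\cF_i\to\Map_{|\Bord^{\theta_i}|}(P,P_i)$. Choose a component of $P_i$ which bounds a component of $U_i$ containing infinitely many copies of $W_{1,1}$, and stabilise there. For every $m$, the $m$-fold stabilising bordism embeds in $U_i$ relative to $P_i$, compatibly with $\theta$-structures by (C1). By the observation above, $F_i\to F$ therefore factors through the $m$-fold stabilisation $F_i^{(m)}$. By the quoted theorem, $\colim_mF_i^{(m)}$ is acyclic. So $F$ is non-empty, and $F_i\to F$ is zero on reduced homology for every $i$. Thus $F$ is acyclic.
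\end{proof}

\subsection{Proof of Theorem \ref{thmC}}\label{sec:proofC}
Fix a closed $\theta$-manifold $P$, and let $F_P$ be the homotopy fibre of $\cZ^\theta\to|\Bord^\theta|$ over $P$. Its points are pairs $(Z,\gamma)$, with $\gamma$ a path from $P$ to $Z$. There is a map $\cN^\theta(P)\to F_P$. A manifold with compact boundary whose end lies in $\cZ^\theta$ is saturated if and only if it is $n$-connected over $B$. So the fibre of this map over $(Z,\gamma)$ is the fibre of
\[
\cF(P,Z)\longrightarrow\Map_{|\Bord^\theta|}(P,Z)
\]
over $\gamma$. By Proposition \ref{prop:compact}, this fibre is acyclic provided that $\cF(P,Z)\neq\emptyset$.

To check this, write $Z$ as the end of a saturated manifold $U'$ with compact boundary $P'$. The existence of $\gamma$ gives a $\theta$-bordism $C\colon P\rightsquigarrow P'$. The relative $(n-1)$-skeleton of $(C,P')$ maps to $U'$ over $B$, relative to $P'$. Attach the mapping cylinder of this map to $C\cup U'$. This adds finitely many cells, of dimension at most $n$. Up to homotopy, the result is obtained from $U'$ by attaching cells of dimension at least $n$, so it is $n$-connected over $B$. By (H2), finitely many surgeries turn $C\cup U'$ into a point of $\cF(P,Z)$.

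Hence $\cN^\theta(P)\to F_P$ is acyclic. By Theorem \ref{thmB}, the space $F_P$ is acyclic for every $P$. This is the first statement.

For the second, let $U_0\supset U_1\supset\cdots$ be neighbourhoods as in the definition of an $n$-stable end. Each $U_i$ is $n$-connected over $B$, so $U_0$ is saturated. Since $\theta$ is $n$-coconnected, Lemma \ref{lem:germs} identifies the fibre of $\cE^\theta\to\cE$ over $Z$ with the monoid $\Map_{/\BO}(B,B)$, as a left module over itself. The group $\mathrm{Aut}(Z)$ acts by module automorphisms, so it preserves the subspace $\hAut(\theta)$. This subspace therefore determines a union of components of $\cZ^\theta$, whose homotopy orbit space for $\hAut(\theta)$ is $\mathrm{BAut}(Z)$. Restrict the scanning map to these components and take homotopy orbits.\qed

\subsection{Proof of Theorem \ref{thmA}}\label{sec:proofA}
Consider the pullback
\[
\cM^u=\cM^\theta(\emptyset)\times_{\cE^\theta}\cE^{\theta_\infty}.
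\]
The scanning maps induce an $\hAut(u)$-equivariant map
\begin{equation}\label{eq:scan}
\cM^u\longrightarrow|\Bord^\theta|_{\emptyset/}\times_{|\Bord^\theta|}|\Bord^{\theta_\infty}|\simeq\Omega^\infty\MT(u).
\end{equation}

Write $\theta_e$ for the $n$-type of the end $e$. Then $\Bord^{\theta_\infty}=\prod_e\Bord^{\theta_e}$, and hence $\cE^{\theta_\infty}=\prod_e\cE^{\theta_e}$. Put $\cZ=\prod_e\cZ^{\theta_e}$. Let $\cM'\subset\cM^u$ be the union of the components where the end lies in $\cZ$ and the manifold is $n$-connected over $B$. On $\cM'$, the map \eqref{eq:scan} factors as
\[
\cM'\longrightarrow\cZ\times_{|\Bord^{\theta_\infty}|}\Omega^\infty\MT(u)\longrightarrow\Omega^\infty\MT(u).
\]
The fibres of the first map are fibres of the maps $\cF(\emptyset,Z)\to\Map_{|\Bord^\theta|}(\emptyset,Z)$. They are empty or acyclic by Proposition \ref{prop:compact}. The second map is a base change of the finite product $\cZ\to|\Bord^{\theta_\infty}|$, which is acyclic by Theorem \ref{thmC}. So \eqref{eq:scan} maps $\cM'$ acyclically onto a union of components.

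Now let $U_i\subset W$ be the union of the $i$-th neighbourhoods of the ends. By Lemma \ref{lem:germs}, the fibre of the forgetful map $\cM^u\to\cM(\emptyset)$ over $W$ is
\[
\colim_i\Map_{/\BO}\big((U_i\to W),(B_\infty\to B)\big),
\]
a colimit of spaces of maps between arrows. The maps $U_i\to B_\infty$ and $W\to B$ are $n$-connected, and $\theta_\infty$ and $\theta$ are $n$-coconnected. So each term is the monoid $\Map_{/\BO}(u,u)$. As before, $\Diff(W)$ acts by module automorphisms and preserves the subspace $\hAut(u)$. This subspace determines a union of components $\cM''\subset\cM'$, with
\[
\cM''\hq\hAut(u)\simeq\BDiff(W).
\]
Restricting \eqref{eq:scan} to $\cM''$ and taking homotopy orbits gives the required map. Its homotopy fibres are empty or acyclic, and its source is connected.\qed

\subsection{Proof of Corollary \ref{corD}}
(i) For $W_\infty$ we have $B_\infty=B=\tau_{>n}\BO$, and $u$ is an equivalence. So $\MT(u)\simeq0$ and $\hAut(u)\simeq\hAut(\theta)$. The map $\theta$ is a principal fibration with group $\Omega\tau_{\leq n}\BO$. Since a point of $B$ is an $n$-connected map $*\to B$, evaluation identifies $\Map_{/\BO}(B,B)$ with the fibre of $\theta$. Hence the action map $\Omega\tau_{\leq n}\BO\to\hAut(\theta)$ is an equivalence, and Theorem \ref{thmA} gives the acyclic map. In particular $H_1(\BDiff(W_\infty))=\mathbb Z/2$. The orientation character is non-trivial, so the corresponding double cover maps acyclically to $\tau_{\leq n}\mathrm{BSO}$, which is simply connected.

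(ii) Let $\theta$ be the $n$-type of $P$. The manifold $W$ is obtained from $P$ by attaching cells of dimension at least $n$, and it is saturated for the evident $\theta$-structure. By (C1), the space $\Str^\theta_\partial(W)$ is contractible. So $\BDiff_\partial(W)$ is a component of $\cN^\theta(P)$, and Theorem \ref{thmB} applies.

(iii) Here $B=\mathrm{BSpin}$, and $u\colon B\sqcup B\to B$ is the fold map. So $\MT(u)\simeq\Sigma\mathrm{MTSpin}(6)$, and $\hAut(u)\simeq\Omega\tau_{\leq3}\BO\times\mathbb Z/2$. The map $\Diff(L)\to\pi_0\hAut(u)$ records the action on the orientation and on the ends, so its kernel is $\Gamma$. The identity component of $\hAut(u)$ has classifying space $K(\mathbb Z/2,2)$, which is simply connected and rationally trivial. By Theorem \ref{thmA}, the space $\mathrm B\Gamma$ has the rational cohomology of a component of $\Omega^{\infty-1}\mathrm{MTSpin}(6)$. This is the free graded-commutative algebra on the positive degree part of $H^{*+5}(\mathrm{BSpin}(6);\mathbb Q)$, and $H^*(\mathrm{BSpin}(6);\mathbb Q)=\mathbb Q[p_1,p_2,e]$.\qed

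\end{document}
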